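\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\sfp}{{\mathsf p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\eu}{eu}

\begin{document}

\title[Blow-up formulae for all descendants of a point]{Blow-up formulae for all descendants of a point in high genus Gromov-Witten theory}
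\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express every descendant of the point class, in all genera, through primary Gromov-Witten invariants of blow-ups at several points. For symplectic six-manifolds the formula is closed: up to normalization, $\tau_k[pt]$ is the trace of the $(k+2)$-nd power of an explicit $q$-difference operator. The cases $k=0,1$ are the formulae of He, Hu, Ke and Qi. In any real dimension $2n\geq 6$, the traces are replaced by Hamiltonians of the Dubrovin-Zhang hierarchy of $\bP^{n-2}$. In dimension six we deduce rationality and integrality of the descendant series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem of symplectic birational geometry is to describe how Gromov-Witten invariants change under blow-up. The model statement says that a point constraint on curves of class $A$ may be removed by blowing up the point and subtracting the class of an exceptional line from $A$. In genus zero this is due to Gathmann \cite{G} for convex varieties and to Hu \cite{H} for symplectic manifolds. He-Hu-Ke-Qi \cite{HHKQ} found its all genera form in real dimension six, together with a formula for the first descendant $\tau_1[pt]$, and Ke \cite{K} proved the analogues for stable pairs. These proofs use a dimension count which leaves a single contact condition in the degeneration formula. From $\tau_2[pt]$ on, several contact conditions survive, and their number grows with the order of the descendant.

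More is known in genus zero. Gathmann \cite{G} wrote certain tangency conditions in terms of blow-ups, and McDuff-Siegel \cite{MS} did so for local tangencies of any order in real dimension four. Iritani \cite{I} decomposed the quantum $D$-module of an arbitrary projective blow-up. In high genus, Bousseau-Wu \cite{BW} obtained a recursion for the local threefold $\cO_{\bP^2}(-1)$. Above dimension six, Lee-Yun \cite{LY} recently showed that even the invariants in pulled back classes can change when a point is blown up. In this paper we give a blow-up formula for arbitrary products of descendants of the point class, in every genus and in every real dimension at least six.

Throughout, $X$ is a closed connected symplectic manifold of real dimension $2n\geq6$, and $p:\tilde X\to X$ is its blow-up at a point. We write $E$ for the exceptional divisor, $e$ for the class of a line in $E$, and $p^!A$ for the lift of $A\in H_2(X,\bZ)$ with $p^!A\cdot E=0$. The class $E_a=E(-E)^a$ is dual to a linear subspace of codimension $a$ in $E$, and $E_{n-1}=[pt]$. The letter $\Gamma$ denotes a possibly empty product
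$$
\Gamma=\tau_{d_1}\alpha_1\cdots\tau_{d_m}\alpha_m,\qquad \alpha_i\in H^{>0}(X,\bQ).
$$
Let $\la\Gamma\ra^X_A\in\bQ((u))$ be the series of invariants with possibly disconnected domains. A connected component of genus $g$ has weight $u^{2g-2}$, and unmarked constant components are excluded.

We regard a blow-up as an insertion. The symbol $M_k$ means: blow up a new point and subtract $ke$ from the curve class. The symbol $N^a_k$ means the same, with the primary insertion $E_a$ added. Each factor of a monomial has its own point, and we extend linearly. For example, if $X_2$ is the blow-up at two points, with exceptional divisors $E,E'$, then
$$
\la M_kN^a_l\,\Gamma\ra^X_A=\la E'_a\cdot p^*\Gamma\ra^{X_2}_{p^!A-ke-le'}.
$$

We first consider dimension six. Write $N_k=N^1_k$, so that the added insertion is $-E^2$. Put
$$
q=e^{iu},\qquad M(z)=1+\sum_{k\geq1}M_kz^k,\qquad N(z)=\sum_{k\geq1}N_kz^k,
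$$
let $\Lambda$ be the operator $f(z)\mapsto f(qz)$, and define
\begin{equation}\label{Lax}
L=\Lambda+iu\left(\frac{N(qz)}{M(qz)}-\frac{N(z)}{M(z)}\right)-\frac{M(qz)M(q^{-1}z)}{z\,M(z)^2}\,\Lambda^{-1}.
\end{equation}
The trace $\Tr$ of an operator $\sum_jf_j(z)\Lambda^j$ is the coefficient of $z^0$ in $f_0$.

\begin{theorem}\label{pt1}
Let $n=3$ and
$$
T_k=\frac{\Tr L^{k+2}}{(k+2)!\,u^2}.
$$
Then for all $X$, $A$, $\Gamma$ and all $k_1,\dots,k_r\geq0$, we have
\begin{equation}\label{main}
\la\tau_{k_1}[pt]\cdots\tau_{k_r}[pt]\,\Gamma\ra^X_A=\la T_{k_1}\cdots T_{k_r}\,\Gamma\ra^X_A .
\end{equation}
\end{theorem}

Each $T_k$ is a polynomial in the symbols. The first four are
\begin{align*}
T_0&=\Big(\frac{\sin(u/2)}{u/2}\Big)^2M_1,\qquad\qquad T_1=\frac{\sin u}{u}\,N_1,\\
T_2&=\frac{5+\cos u}{6}\Big(\frac{\sin(u/2)}{u/2}\Big)^2M_1^2-\frac{2+4\cos u}{3}\Big(\frac{\sin u}{u}\Big)^2M_2,\\
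T_3&=\frac{\sin u}{6u}\Big((4-\cos u)M_1N_1-\cos u\,(1+2\cos u)N_2\Big).
\end{align*}
The first line is the disconnected form of Theorems 1.1 and 1.2 of \cite{HHKQ}. The formula can also be read backwards, and then it computes invariants of $\tilde X$ with any multiplicity along $E$.

\begin{theorem}\label{pt2}
Let $n=3$. Then $T_0,T_1,\dots$ freely generate the $\bC((u))$-algebra of polynomials in $M_k,N_k$, $k\geq1$, and they are the only polynomials for which \eqref{main} always holds. Each $M_k$ and each $iuN_k$ is a polynomial in $u^2T_0,\dots,u^2T_{2k-1}$. Its coefficients lie in $\bQ(q)$ and have poles only at $0$, $\infty$ and roots of unity.
\end{theorem}

The operator \eqref{Lax} is the Lax operator of the Toda hierarchy, which governs the Gromov-Witten theory of $\bP^1$. In higher dimensions, $\bP^1$ is replaced by $\bP^{n-2}$. Let $\Theta_k(w;\epsilon^2,Q)$ be the $k$-th Hamiltonian density attached to the point class in the Dubrovin-Zhang hierarchy of $\bP^{n-2}$. It is a series in jet variables $w_{a,s}$, $0\leq a\leq n-2$, $s\geq0$, whose definition is recalled in Section 2.

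\begin{theorem}\label{pt3}
For every $n\geq3$, formula \eqref{main} holds with
$$
T_k=u^{-2}\,[z^0]\,\Theta_k(w;-u^2,-z^{-1}),
$$
where
\begin{equation}\label{jets}
w_{a,s}=-u^2(z\partial_z)^{s+1}\frac{\sum_{j\in\bZ}N^a_jz^j}{\sum_{j\in\bZ}M_jz^j}-\delta_{a,n-3}\delta_{s,1}.
\end{equation}
Here $T_k$ is expanded in the symbols $M_j-\delta_{j,0}$ and $N_j^a$. Only finitely many terms contribute to each power of $u$ in \eqref{main}.
\end{theorem}

The hypothesis $\alpha_i\in H^{>0}$, which is also made in \cite{HHKQ}, is removed in Theorem \ref{unit} by adding a correction term. For $n\geq4$ the densities $\Theta_k$ are determined by the invariants of $\bP^{n-2}$, but we do not give a Lax form for them. Blow-ups along curves are not treated here.

By Theorem \ref{pt1}, descendants of a point on a six-manifold are controlled by the generalized BPS numbers of its blow-ups. This has the following consequence.

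\begin{proposition}\label{BPS}
Let $n=3$, $\alpha_1,\dots,\alpha_m\in H^4(X,\bZ)$ and $c=\int_Ac_1(X)$. Then
$$
(iu)^{c-\sum k_j}\,q^{c/2}\prod_{j=1}^r(k_j+2)!\cdot\la\tau_{k_1}[pt]\cdots\tau_{k_r}[pt]\,\tau_0\alpha_1\cdots\tau_0\alpha_m\ra^X_A
$$
is a rational function of $q$ with poles only at $0$, $\infty$ and roots of unity. Its Laurent expansion at $q=0$ has integer coefficients.
\end{proposition}

For projective threefolds, rationality of this kind is predicted by the descendant correspondence of \cite{MNOP}.

As in \cite{HHKQ}, we first prove that a universal formula exists and then determine it on an example. Existence comes from the absolute/relative correspondence of Maulik-Pandharipande \cite{MP} and Hu-Li-Ruan \cite{HLR}. Our example is $\bP^{n-1}\times\bP^1$ with its fiber classes; its blow-up is a master space of the kind used in \cite{I}. We show by localization that its potential satisfies the same differential equations as the potential of $\bP^{n-2}$. Hence the universal blow-up series is a tau function (Theorem \ref{tau}). The divisor equation for $E$ then identifies the descendants of the point with the conserved quantities of this solution.

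Section 2 fixes notation and states the results that we quote. Section 3 contains the comparison lemmas, and Section 4 the localization. Theorems \ref{pt1}, \ref{pt2} and \ref{pt3} are proved in Section 5, and Proposition \ref{BPS} in Section 6.

\section{Preliminaries}

Put $\hbar=u^2$. A bracket with a genus subscript denotes a connected invariant. For projective targets we use the agreement of symplectic and algebraic invariants \cite{LT}. To allow descendants of the unit, we adopt the following convention: \emph{every disconnected bracket, absolute or relative, carries the extra insertion $\exp\bc$, where $\bc=\sum_{d\geq0}c_d\tau_d1$.} The brackets of Section 1 are obtained at $\bc=0$.

Give the insertion $\tau_d\alpha$ the degree $d-1+\frac12\deg\alpha$. A connected invariant of genus $g$ and class $A$ vanishes unless its insertions have total degree
\begin{equation}\label{dimension}
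\int_Ac_1(X)+(n-3)(1-g).
\end{equation}
Write $\sfp_k=\tau_k[pt]$. We grade the variables by
$$
\deg\sfp_k=k+n-1,\qquad\deg\hbar=3-n,\qquad\deg c_d=1-d.
$$
Fix $X,A,\Gamma$ and a monomial in $\bc$. The number of nonconstant components of a domain is bounded by Gromov compactness. A constant component of genus zero contributes only if it has two insertions other than the $\sfp_k$. So the number of components of genus zero is bounded, and \eqref{dimension} shows that
\begin{equation}\label{finite}
\text{only finitely many monomials $f$ in the $\sfp_k$ contribute to }\la f\,\Gamma\ra^X_A .
\end{equation}

Next we recall the degeneration formula \cite{LR,Li}. A weighted partition $\nu$ is a finite multiset of pairs $(d,j)$ with $d\geq1$ and $0\leq j\leq n-1$. Such a pair prescribes a contact of order $d$ with a divisor $\bP^{n-1}$, weighted by the $j$-th power of the hyperplane class. We give it degree $nd-1+j$. Let $l(\nu)$ be the number of pairs, $|\nu|=\sum d$ and $\mathfrak z(\nu)=|\mathrm{Aut}\,\nu|\prod d$. Let $\nu^\vee$ be obtained by replacing each $j$ by $n-1-j$.

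Cut $X$ along the boundary of a small ball. The pieces are $(\tilde X,E)$ and $(\bP^n,D)$, where $D$ is a hyperplane. If we first blow up a point inside the ball, the second piece becomes $(\tilde\bP^n,D)$. The classes in $\Gamma$ can be supported outside the ball. Let $\ell$ be the class of a line. For a monomial $f$ in the $\sfp_k$ and a monomial $\gamma$ in the $\tau_iE_a$, $0\le a\leq n-2$, we get
\begin{align}
\la f\,\Gamma\ra^X_A&=\sum_\nu\mathfrak z(\nu)\hbar^{l(\nu)}\la f\,|\,\nu^\vee\ra^{\bP^n,D}_{|\nu|\ell}\ \la p^*\Gamma\,|\,\nu\ra^{\tilde X,E}_{p^!A-|\nu|e},\label{deg1}\\
\la\gamma\cdot p^*\Gamma\ra^{\tilde X}_{p^!A-ke}&=\sum_\nu\mathfrak z(\nu)\hbar^{l(\nu)}\la\gamma\,|\,\nu^\vee\ra^{\tilde\bP^n,D}_{|\nu|\ell-ke}\ \la p^*\Gamma\,|\,\nu\ra^{\tilde X,E}_{p^!A-|\nu|e}.\label{deg2}
\end{align}
The sums are finite, since $p^!A-|\nu|e$ must have nonnegative area. From \cite[Section 7]{HLR} we quote
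\begin{equation}\label{cap}
\la\tau_{n(d-1)+j}[pt]\,|\,(d,n-1-j)\ra^{\bP^n,D}_{0,d\ell}\neq0 .
\end{equation}

Finally we recall the hierarchy of $B=\bP^{n-2}$. Let $h$ be the hyperplane class, and put
$$
F^B(\bt;\epsilon^2,Q)=\sum_{g,d,m}\frac{\epsilon^{2g}Q^d}{m!}\la\bt,\dots,\bt\ra^B_{g,d},\qquad\bt=\sum_{i\geq0}\sum_{a=0}^{n-2}t^a_ih^a\psi^i,
$$
with $m$ insertions. Write $\partial_{a,i}=\partial/\partial t^a_i$ and $x=t^0_0$. By the string equation, the series $w^B_{a,s}=\partial_x^{s+1}\partial_{a,0}F^B$ become formal coordinates after their constant terms are subtracted. So there are unique series $\Omega_{a,i;b,j}$ with
\begin{equation}\label{DZ}
\partial_{a,i}\partial_{b,j}F^B=\Omega_{a,i;b,j}(w^B;\epsilon^2,Q).
\end{equation}
We set $\Theta_k=\Omega_{0,0;n-2,k+1}$. The quantum cohomology of $B$ is semisimple, so $F^B$ is given by Givental's formula \cite{T} and the following theorem applies.

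\begin{theorem}[Buryak-Posthuma-Shadrin \cite{BuPS}]\label{poly}
The coefficient of $\epsilon^{2g}$ in $\Omega_{a,i;b,j}$ is a polynomial in the variables $w_{a',s}$, $s\geq1$, over $\bQ[Q][[w_{0,0},\dots,w_{n-2,0}]]$. It is homogeneous of weight $2g$ when $w_{a',s}$ has weight $s$.
\end{theorem}

For $B=\bP^1$ the hierarchy is the extended Toda hierarchy \cite{Ge,OP,CDZ,DZ}. Let $\partial_xw_{a,s}=w_{a,s+1}$, and put
$$
\Lambda=e^{\epsilon\partial_x},\qquad\nabla=\frac{\Lambda-1}{\epsilon\partial_x},\qquad v=\nabla w_{1,0},\qquad\phi=\Lambda^{-1}\nabla^2w_{0,0}.
$$
If $\res$ denotes the coefficient of $\Lambda^0$, then by \cite[Section 1]{DZ},
\begin{equation}\label{Toda}
\nabla\Theta_k=\frac1{(k+2)!}\res\big(\Lambda+v+Qe^{\phi}\Lambda^{-1}\big)^{k+2}.
\end{equation}
The references state Theorem \ref{poly} and \eqref{Toda} at $Q=1$. The power of $Q$ in each monomial is restored by the dimension constraint.

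\section{Comparison lemmas}

We begin with a form of the correspondence of \cite{MP,HLR} which keeps track of the powers of $\hbar$.

\begin{lemma}\label{universal}
Let $k\in\bZ$ and let $\gamma$ be a monomial in the $\tau_iE_a$. There is an element $Z_{k,\gamma}\in\bQ[\sfp]((\hbar))[[\bc]]$, homogeneous of degree $(n-1)k+\deg\gamma$, such that for all $X$ of real dimension $2n$ and all $A,\Gamma$,
\begin{equation}\label{3-1}
\la\gamma\cdot p^*\Gamma\ra^{\tilde X}_{p^!A-ke}=\la Z_{k,\gamma}\,\Gamma\ra^X_A .
\end{equation}
For fixed $\gamma$ and a fixed monomial in $\bc$, its order in $\hbar$ is bounded below independently of $k$.
\end{lemma}

\begin{proof}
Let $W$ be the graded vector space with basis the weighted partitions. Define
\begin{align*}
C(f)&=\sum_\nu\mathfrak z(\nu)\hbar^{l(\nu)}\la f\,|\,\nu^\vee\ra^{\bP^n,D}_{|\nu|\ell}\cdot\nu,\\
C_{k,\gamma}&=\sum_\nu\mathfrak z(\nu)\hbar^{l(\nu)}\la\gamma\,|\,\nu^\vee\ra^{\tilde\bP^n,D}_{|\nu|\ell-ke}\cdot\nu .
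\end{align*}
The contact conditions lower the virtual dimension by $|\nu|-l(\nu)$. It follows that $C$ preserves degrees and that $C_{k,\gamma}$ has degree $(n-1)k+\deg\gamma$. In particular each monomial in $\hbar,\bc$ comes with finitely many $\nu$.

A component of genus $g$ with $l$ contact points has weight $\hbar^{g-1+l}$. The exponent is negative only if $g=l=0$. Such a component is constant or has class $de$ with $d>0$. By stability or by \eqref{dimension}, it must carry a marking, and in $C(f)$ it must carry a marking from $\bc$. Hence the order in $\hbar$ is at least minus the number of markings from $\gamma$ and $\bc$. So $C_{k,\gamma}\in W((\hbar))[[\bc]]$, and $C$ extends to a $\bQ((\hbar))[[\bc]]$-linear map
$$
C:\bQ[\sfp]((\hbar))[[\bc]]\longrightarrow W((\hbar))[[\bc]].
$$

At $\bc=0$ the map $C$ has no negative powers of $\hbar$. Modulo $\hbar$, every component has genus zero and one contact point. If this contact corresponds to the pair $(d,j)$ of $\nu$, the component carries insertions of total degree $nd-1+j>0$. So it carries at least one insertion, and if it carries exactly one, that insertion is $\sfp_{n(d-1)+j}$. By \eqref{cap}, modulo $\hbar$ and $\bc$,
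$$
C\Big(\prod_{i=1}^r\sfp_{n(d_i-1)+j_i}\Big)=\text{(nonzero constant)}\cdot\{(d_i,j_i)\}_{i=1}^r+\text{terms with }l(\nu)<r .
$$
This is an isomorphism $\bQ[\sfp]\to W$. Therefore $C$ is invertible, and the coefficient of each monomial in $\bc$ in $C^{-1}$ lowers the order in $\hbar$ by a bounded amount. Put $Z_{k,\gamma}=C^{-1}C_{k,\gamma}$. Comparing \eqref{deg1} with \eqref{deg2} gives \eqref{3-1}.
\end{proof}

Point classes and exceptional classes of other blow-ups are allowed in $\Gamma$. So the lemma can be applied at one point after another, and a blow-up at several points corresponds to the product of the elements $Z_{k,\gamma}$. Thus, inside a bracket, we may replace the symbols of Section 1 by
\begin{equation}\label{symbols}
M_k=Z_{k,\emptyset}|_{\bc=0},\qquad N^a_k=Z_{k,\tau_0E_a}|_{\bc=0}.
\end{equation}

Put $\sigma_k=\hbar\sfp_k$, which has degree $k+2$, and let $\deg z=1-n$, $\deg t^a_i=-i-a$. Consider the rings
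$$
\cR=\bQ[z^{\pm1}]((\hbar))[[\sigma,\bt,\bc]]\ \supset\ \cR_0=\bQ[z^{\pm1}][[\hbar,\sigma,\bt,\bc]].
$$
By \eqref{finite}, elements of $\cR$ can be inserted in brackets. Let $\bt_E=\sum t^a_i\tau_iE_a$, extend $Z_{k,\gamma}$ linearly in $\gamma$, and define the \emph{blow-up series}
$$
\cZ=\sum_{k\in\bZ}z^kZ_{k,\exp\bt_E}.
$$
By Lemma \ref{universal} it is an element of $\cR$ of degree zero.

We shall determine $\cZ$ on $Y=\bP^{n-1}\times\bP^1$. Let $\ell$ and $H$ be a line and a hyperplane in the first factor, and put $\bb=\sum_{j\geq0}b_j\tau_jH^{n-1}$. Omitting unmarked constant maps, define
\begin{align*}
F^Y&=\sum_{g,d}\hbar^gy^d\la\exp(\bb+\bc)\ra^Y_{g,d\ell},\\
F^{\tilde Y}&=\sum_{g,d,k}\hbar^gy^dz^k\la\exp(\bt_E+\bb+\bc)\ra^{\tilde Y}_{g,d\ell-ke},\\
\chi(\sigma_k)&=\sum_{g,d}\hbar^gy^d\la\tau_k[pt]\exp(\bb+\bc)\ra^Y_{g,d\ell}.
\end{align*}
By \eqref{dimension}, $\chi(\sigma_k)$ vanishes at $y=\bc=0$, and a given monomial in $y,\bc$ occurs in it for only finitely many $k$. So substitution defines a ring homomorphism
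$$
\chi:\cR\longrightarrow\bQ[z^{\pm1}]((\hbar))[[y,\bb,\bt,\bc]].
$$
It preserves degrees if we put $\deg y=n$ and $\deg b_j=2-n-j$.

\begin{lemma}\label{faithful}
If $f\in\cR$ and $\chi(f)$ contains no negative power of $\hbar$, then $f\in\cR_0$. In particular $\chi$ is injective.
\end{lemma}

\begin{proof}
Let $\bar\sigma_k$ be the value of $\chi(\sigma_k)$ at $\hbar=\bc=0$. We first show that the $\bar\sigma_k$ are algebraically independent. In genus zero the point insertion selects one fiber of $Y\to\bP^1$, so
$$
\frac{\partial\bar\sigma_k}{\partial b_j}\Big|_{\bb=0}=\sum_dy^d\la\tau_k[pt],\tau_j[pt]\ra^{\bP^{n-1}}_{0,d}.
$$
Only the term with $nd=k+j+n$ can be nonzero. Write $k=nd_k-a_k$ with $0\leq a_k\leq n-1$. For $k\geq1$, the mirror theorem \cite{Gi} gives
$$
\rho_k:=\la\tau_{k-1}[pt],H^{a_k}\ra_{0,d_k}=d_k^{a_k}/(d_k!)^n\neq0.
$$
Put $\rho_0=1$. Suppose that $nd=k+j+n$. The divisor equation, followed by the topological recursion relation at both markings, gives
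$$
d\,\la\tau_k[pt],\tau_j[pt]\ra_{0,d}=\rho_k\rho_j\la H^{n-1-a_k},H^{n-1-a_j},H\ra_{0,d-d_k-d_j}=\rho_k\rho_j .
$$
So at $y=1$, after rescaling rows and columns, the Jacobian matrix has entry $1/(k+j+n)$ if $n$ divides $k+j$, and $0$ otherwise. For $0\leq k,j<nm$, sorting the indices by their residues modulo $n$ turns it into a direct sum of Cauchy matrices of size $m$. These are invertible for every $m$, and the independence follows.

To prove the lemma we may assume that $f$ is homogeneous. Suppose $f\notin\cR_0$. Among the monomials in $\bc$ whose coefficient in $f$ has a negative power of $\hbar$, choose one with the fewest factors, and call its coefficient $f'$. The $\chi(\sigma_k)$ have no negative powers of $\hbar$, so the hypothesis implies that $\chi(f')|_{\bc=0}$ has none. Choose a monomial in $z,\bt$ whose coefficient $f''$ in $f'$ has a negative power of $\hbar$. Since $\deg\sigma_k=k+2$ and $\deg\hbar\leq0$, homogeneity gives $f''\in\bQ[\sigma]((\hbar))$. The lowest coefficient of $f''$ is then a nonzero polynomial relation among the $\bar\sigma_k$, a contradiction. Injectivity follows by applying the first assertion to $\hbar^{-m}f$ for all $m$.
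\end{proof}

\begin{lemma}\label{test}
The series $\cF=\hbar\log\cZ$ is defined and lies in $\cR_0$, and
$$
\chi(\cF)=F^{\tilde Y}-F^Y .
$$
\end{lemma}

\begin{proof}
Every connected component of a stable map of class $d\ell$ lies in one fiber of $Y\to\bP^1$. Since the point class of $\bP^1$ has square zero, a component with two point insertions contributes zero. Hence for $f\in\cR$,
\begin{equation}\label{character}
\sum_dy^d\la f\exp\bb\ra^Y_{d\ell}=\chi(f)\exp(F^Y/\hbar).
\end{equation}
For $f=\cZ$ the left side is $\exp(F^{\tilde Y}/\hbar)$, by \eqref{3-1}. Setting $y,\bb,\bt,\bc$ equal to zero, we see that the value of $\cZ$ at $\sigma=\bt=\bc=0$ is the exponential of $\sum_{g,\,d>0}\hbar^{g-1}z^{-d}\la\ \ra^{\tilde Y}_{g,de}$. By \eqref{dimension} only $g\geq2$ occurs, so this value is $1+O(\hbar)$. Thus $\log\cZ$ is defined and $\chi(\cF)=F^{\tilde Y}-F^Y$. Lemma \ref{faithful} gives $\cF\in\cR_0$.
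\end{proof}

\begin{lemma}\label{divisor}
There is a constant $\kappa_0\in\bQ$ such that
\begin{align*}
\partial_x\cF={}&z\partial_z\cF-\sum_{i\geq0}\sum_{a=0}^{n-3}t^a_{i+1}\partial_{a+1,i}\cF-\sum_{i\geq0}t^{n-2}_{i+1}\sigma_i+\sum_{i\geq0}c_{i+1}\partial_{0,i}\cF\\
&+\frac12\int_{\tilde Y}E\Big(c_0+\sum_at^a_0E_a\Big)^2+\kappa_0\hbar .
\end{align*}
\end{lemma}

\begin{proof}
Apply \eqref{3-1} with $\tau_i[pt]$ included in $\Gamma$, and \eqref{character} with $f=\sigma_i\cZ$. It follows that adding one insertion $\tau_i[pt]$ to the connected series $F^{\tilde Y}$ gives $\chi(\sigma_i)$. We have $E\cdot1=E_0$, $E\cdot E_a=-E_{a+1}$, $E_{n-1}=[pt]$ and $E\cdot H=0$. So the image of the required identity under $\chi$ is the divisor equation for $E$ on $\tilde Y$, the last two terms being the usual contributions of constant maps of genus zero and one. Now use the injectivity of $\chi$.
\end{proof}

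\section{The blow-up series as a tau function}

The aim of this section is the following result.

\begin{theorem}\label{tau}
Put $w_{a,s}=-\partial_x^{s+1}\partial_{a,0}\cF$. Then for all $a,b,i,j$, the following identity holds in $\cR_0$:
\begin{equation}\label{4-1}
-\partial_{a,i}\partial_{b,j}\cF=\Omega_{a,i;b,j}(w;-\hbar,-z^{-1}).
\end{equation}
\end{theorem}

The right side is defined. Indeed, the value of $w_{a,0}$ at $\hbar=\sigma=\bt=\bc=0$ is $-\sum_{d>0}z^{-d}\la E,E_a\ra^{\tilde Y}_{0,de}$, which vanishes by \eqref{dimension}.

Write $\bP^{n-1}=\bC^{n-1}\cup H$, and let $\tilde Y$ be the blow-up of $Y$ at $(0,0)$. Let $(\bC^*)^2$ act by scaling $\bC^{n-1}$ with weight $\lambda$, and on $\bP^1$ with tangent weight $\mu$ at $0$. The fiber of $\tilde Y\to\bP^1$ over $0$ is $E\cup S$, where $S$ is the blow-up of $\bP^{n-1}$ at the origin. We identify $E\cap S$ with $B=\bP^{n-2}$, and put
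$$
\eta=\lambda-h .
$$
This fiber contains three components of the fixed locus:
\begin{itemize}
\item $B$, whose normal bundle has Chern roots $\eta$ and $\mu-\eta$;
\item a point $P\in E$, with tangent weights $\mu$ and $\lambda-\mu$, the latter $n-1$ times;
\item $H\subset S$, whose normal bundle is the sum of a trivial line bundle of weight $\mu$ and a line bundle of weight $-\lambda$.
\end{itemize}
The other invariant irreducible curves in the fiber are the lines from $B$ to $P$, of class $e$, and the lines from $B$ to $H$, of class $\ell-e$. Both families are parametrized by $B$.

We lift $E_a$ to the equivariant class $E(\lambda-E)^a$. This lift restricts to $\eta h^a$ on $B$, to a multiple of $\mu$ at $P$, and to zero on all other fixed components. We lift $H^{n-1}$ to $[H\times\bP^1]^{n-1}$, which vanishes on $B$. Let $F_\lambda$ be the equivariant version of $F^{\tilde Y}$, evaluated at $\mu=0$. Its coefficients are polynomials in $\lambda$, and it equals $F^{\tilde Y}$ at $\lambda=0$.

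At $\mu=0$ the normal bundle of $B$ becomes $\cN\oplus\cN^\vee$, with $c_1(\cN)=\eta$. Let $\pi$ and $f$ be the universal curve and map over $\overline{\mathcal M}_{g,m}(B,d)$. Let $F^{tw}$ be the potential of $B$ with weights $\hbar^gz^{-d}$, twisted by the inverse equivariant Euler class $1/\eu(R\pi_*f^*(\cN\oplus\cN^\vee))$. The next lemma is a special case of the quantum Riemann-Roch theorem of Coates-Givental \cite{CG}. We include a proof to fix the signs.

\begin{lemma}\label{twist}
Up to a term independent of $\bt$,
$$
F^{tw}(\eta\bt)=-\lambda^{-2}F^B\big(\lambda\bt+\psi(1-\lambda/\eta);\,-\lambda^2\hbar,\,-z^{-1}\big).
$$
\end{lemma}

\begin{proof}
By Serre duality the twisting class is $(-1)^{d+g-1}\eu(V)$, where
$$
V=R\pi_*(f^*\cN\otimes\omega_\pi)-R\pi_*f^*\cN .
$$
Let $K=c_1(\omega_\pi)$. The Todd class of $\pi$ is $K/(e^K-1)$ plus a class supported on the nodes, where $K$ vanishes. So Grothendieck-Riemann-Roch gives $\mathrm{ch}\,V=\pi_*(Kf^*e^\eta)$. With the nilpotent class $\theta=\log(\eta/\lambda)$, we obtain $\eu(V)=\lambda^{2g-2}\exp\pi_*(Kf^*\theta)$. Put
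$$
\kappa=\pi_*(\psi_{m+1}f^*\theta)=\pi_*(Kf^*\theta)+\sum_{i=1}^m\mathrm{ev}_i^*\theta .
$$
Then the twisting class is $(-1)^{d+g-1}\lambda^{2g-2}e^\kappa\prod_i\mathrm{ev}_i^*(\lambda/\eta)$.

It remains to remove $e^\kappa$. Let $G(s,\bt)$ be the potential of $B$ twisted by $e^{s\kappa}$. On the universal curve $\overline{\mathcal M}_{g,m+1}(B,d)$ we have $\pi^*\kappa=\kappa-\mathrm{ev}_{m+1}^*\theta$ and $\psi_{m+1}\pi^*\psi_i=\psi_{m+1}\psi_i$. Hence, up to a constant, $\partial_sG$ is the derivative of $G$ in the direction $\psi\theta e^{-s\theta}$. Integrating from $0$ to $1$ gives $G(1,\bt)=G(0,\bt+\psi(1-e^{-\theta}))$ up to a constant, which proves the lemma.
\end{proof}

\begin{lemma}\label{local}
There is a power series $\bs'$ in $\psi,\hbar,z^{-1},yz,\bb,\bc$, with coefficients in $H^*(B)[\lambda^{\pm1}]$ and vanishing at $z^{-1}=yz=\bc=0$, such that $\bs=\psi(1-\lambda/\eta)+\bs'$ satisfies
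\begin{equation}\label{4-2}
-\partial_{a,i}\partial_{b,j}F_\lambda=(\partial_{a,i}\partial_{b,j}F^B)(\lambda\bt+\bs;\,-\lambda^2\hbar,\,-z^{-1})
\end{equation}
for all $a,b,i,j$.
\end{lemma}

\begin{proof}
Call a marking exceptional if it carries some $\tau_iE_a$. We apply virtual localization \cite{GP} to a connected invariant with at least two exceptional markings. Only maps to the fiber over $0$ contribute. The fixed loci are indexed by connected graphs with vertices over $B$, $P$ or $H$, in which every edge joins a vertex over $B$ to a vertex over $P$ or $H$. An edge of degree $d$ has tangent weight $\omega=\eta/d$ at $B$ if it leads to $H$, and $\omega=(\mu-\eta)/d$ if it leads to $P$. At the other end it has the opposite weight. As $\lambda$ and $\mu$ are independent, every node on an edge has nonzero smoothing weight. So the usual graph formula applies. We estimate the order of its factors along $\mu=0$.

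\emph{Edges.} The line covered by an edge lies in $E$ or in $S$, and the normal bundle of this divisor has degree $-1$ on it. So the denominator of the edge factor comes from moving sections of $TE$ or $TS$. Their weights are nonzero multiples of $\lambda-\mu$ or of $\lambda$. The edge factor therefore has order at least $0$.

\emph{Nodes.} A node between an edge and a stable vertex gives $1/(\omega-\psi)$, of order $0$. A node between two edges gives $1/(\omega_1+\omega_2)$. This has order $0$, unless the node lies over $B$ and joins an edge to $P$ with an edge to $H$ of the same degree $d$. In that case it equals $d/\mu$, and we call the corresponding unstable vertex \emph{balanced}.

\emph{Vertices.} Consider a vertex with $r$ edges, over a fixed component with normal bundle $\cN'$. It gives $\eu(\cN')$ at each of the $r$ flags, divided by $\eu(R\pi_*f^*\cN')$; for an unstable vertex the denominator is $\eu(\cN')$. Over $B$ this has order $0$. Over $P$ or $H$ it has order at least $r-1$, because $\cN'$ has one trivial summand of weight $\mu$ and its other weights are nonzero at $\mu=0$.

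The remaining factors are the insertions and the weights $\omega$ at unmarked free ends of edges. They have order at least $0$, and an exceptional marking over $P$ or $H$ has order at least $1$.

Now delete all unbalanced vertices over $B$, keeping the adjacent edges as legs. Consider a connected piece of what remains. Suppose that it has $v$ vertices over $P\cup H$, $\beta$ balanced vertices, $l$ legs and $m$ exceptional markings. It has $2\beta+l$ edges, counting the legs, and $\beta\geq v-1$ by connectedness. So its order is at least
$$
(2\beta+l-v)-\beta+m\ \geq\ l+m-1 .
$$
If no vertex was deleted, the graph is one piece with $m\geq2$, and it contributes zero at $\mu=0$. Otherwise every piece has $l\geq1$. The contribution is then regular at $\mu=0$, and it vanishes there unless $l=1$ and $m=0$ for every piece. In the latter case connectedness implies that exactly one vertex was deleted. This vertex carries all the exceptional markings, so it is stable.

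Thus the surviving graphs consist of one stable vertex over $B$ with any number of one-legged pieces attached. The sum over all such pieces, including the flag and node factors, acts at this vertex as an insertion $\bs_0$. It is independent of $\bt$, and it vanishes at $z^{-1}=yz=0$ since every piece contains an edge. Consequently $F_\lambda$ agrees with $F^{tw}(\eta\bt+\bc+\bs_0)$ up to terms of degree at most one in $\bt$. Lemma \ref{twist} now gives \eqref{4-2} with $\bs'=\lambda(\bc+\bs_0)/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tau}]
We first check that the substitution in \eqref{4-2} can be made in \eqref{DZ}. Let $I\subset\bQ[\epsilon^2,Q,t^a_i]$ be the ideal generated by all the variables except $t^1_1,\dots,t^{n-2}_1$. The insertions $\tau_1h^a$ with $a\geq1$ have positive degree. By the dimension constraint, $F^B$ and its derivatives therefore lie in the $I$-adic completion. Moreover $w^B_{a,0}$ vanishes modulo $I$, since a product of $r$ cotangent classes vanishes on $\overline{\mathcal M}_{0,r+2}$. By Theorem \ref{poly}, \eqref{DZ} is an identity in this completion. The term $\psi(1-\lambda/\eta)=-\sum_{a\geq1}\psi h^a/\lambda^a$ shifts only $t^1_1,\dots,t^{n-2}_1$. So the substitution sends $I$ to series without constant term, and it is legitimate.

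Put $w^\lambda_{a,s}=-\partial_x^{s+1}\partial_{a,0}F_\lambda$. Since $\bs$ does not depend on $\bt$, \eqref{4-2} shows that the substitution sends $w^B_{a,s}$ to $\lambda^{-s}w^\lambda_{a,s}$. It sends $\epsilon^{2g}$ to $\lambda^{2g}(-\hbar)^g$. By the homogeneity in Theorem \ref{poly} the powers of $\lambda$ cancel, and we obtain
$$
-\partial_{a,i}\partial_{b,j}F_\lambda=\Omega_{a,i;b,j}(w^\lambda;-\hbar,-z^{-1}).
$$
Each coefficient of this identity is a finite sum of polynomials in $\lambda$, so we may set $\lambda=0$. As $F^Y$ does not depend on $\bt$, Lemma \ref{test} shows that the result is the image of \eqref{4-1} under $\chi$. The theorem follows from Lemma \ref{faithful}.
\end{proof}

\section{Formulae for blow-up at a point}

We first prove the general formula, in which descendants of the unit are allowed.

\begin{theorem}\label{unit}
Let $n\geq3$ and $w_{a,s}=-\hbar\,\partial_x^{s+1}\partial_{a,0}\log\cZ|_{\bt=0}$. Then in $\cR$, and hence inside every bracket,
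$$
\tau_k[pt]=\frac1\hbar\,[z^0]\Big(\Theta_k-\sum_{i\geq0}c_{i+1}\Omega_{0,i;n-2,k+1}\Big)(w;-\hbar,-z^{-1}).
$$
The right side involves only blow-ups with primary exceptional insertions.
\end{theorem}

\begin{proof}
Apply $\partial_{n-2,k+1}$ to Lemma \ref{divisor} and set $\bt=0$. This gives
$$
\Big(\partial_x-\sum_{i\geq0}c_{i+1}\partial_{0,i}\Big)\partial_{n-2,k+1}\cF=z\partial_z\,\partial_{n-2,k+1}\cF-\sigma_k .
$$
The first term on the right has no $z^0$ coefficient. The left side is computed by Theorem \ref{tau}.
\end{proof}

From now on $\bc=0$. By the $x$-axis we mean the locus where all the $t^a_i$ other than $x$ vanish.

\begin{proof}[Proof of Theorem \ref{pt3}]
We have $\int E^2E_a=\delta_{a,n-3}$. So on the $x$-axis Lemma \ref{divisor} gives
$$
\partial_x\partial_{a,0}\cF=z\partial_z\,\partial_{a,0}\cF+\delta_{a,n-3}\,x .
$$
By \eqref{symbols}, the value of $\partial_{a,0}\cF$ at $\bt=0$ is $\hbar\sum N^a_jz^j/\sum M_jz^j$. Hence the $w_{a,s}$ of Theorem \ref{unit} are given by \eqref{jets}, and $\sfp_k=T_k$ in $\cR$. Multiplying these identities and taking brackets gives \eqref{main}.

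It remains to justify the expansion in the symbols. Both $\sum M_jz^j-1$ and $\hbar\sum N^a_jz^j$ are power series in $\hbar$ and the $\sfp_i$ over $\bQ[z^{\pm1}]$, without constant term. This follows from $\cF\in\cR_0$, because the genus zero invariants of the classes $de$ with at most one insertion $E_a$ vanish by \eqref{dimension}. By homogeneity, a given monomial in $\hbar,\sfp$ occurs in only finitely many of the $M_j$ and $N_j^a$. So it occurs in only finitely many terms of the expansion of $T_{k_1}\cdots T_{k_r}$. Together with \eqref{finite}, this proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pt1}]
Let $n=3$. Then $\deg\hbar=0$ and $\deg\sfp_i=i+2$, while $M_j$ and $N_j$ have degrees $2j$ and $2j+1$. Hence $M_j=0$ for $j<0$ and $N_j=0$ for $j\leq0$. Also $M_0=1$, by the computation of the constant term in Lemma \ref{test}, because the classes $de$ with $d>0$ have positive virtual dimension. So at $\bt=0$ we have $\cZ=M(z)$ and $\partial_{1,0}\cZ=N(z)$.

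Integrating Lemma \ref{divisor} and its first derivatives along the $x$-axis, we find
\begin{align*}
\log\cZ&=\frac{x^3}{6\hbar}+\kappa_0x+\log M(ze^x),\\
\partial_{1,0}\log\cZ&=\frac{N(ze^x)}{M(ze^x)},\\
\partial_{1,k+1}\log\cZ&=R_k(ze^x)-x\,\sfp_k,
\end{align*}
where $R_k(z)$ is the value of the last left side at $x=0$.

Take $\epsilon=iu$. Then $-\cF=\epsilon^2\log\cZ$, and $\Lambda=e^{\epsilon\partial_x}$ acts on functions of $ze^x$ by $z\mapsto qz$. We evaluate \eqref{Toda} on the solution of Theorem \ref{tau}, with $Q=-z^{-1}$. On the $x$-axis,
\begin{align*}
v&=\epsilon(\Lambda-1)\partial_{1,0}\log\cZ=iu\,(\Lambda-1)\frac{N(ze^x)}{M(ze^x)},\\
\phi&=(\Lambda-2+\Lambda^{-1})\log\cZ=-x+\log\frac{M(qze^x)M(q^{-1}ze^x)}{M(ze^x)^2}.
\end{align*}
Thus $\Lambda+v+Qe^\phi\Lambda^{-1}$ is the operator \eqref{Lax} in the variable $ze^x$. By Theorem \ref{tau}, the left side of \eqref{Toda} is $\epsilon(\Lambda-1)\partial_{1,k+1}\log\cZ$. Setting $x=0$, we get
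$$
iu\big(R_k(qz)-R_k(z)\big)+u^2\sfp_k=\frac{\res L^{k+2}}{(k+2)!}.
$$
The coefficient of $z^0$ gives $\sfp_k=T_k$. Multiplying these identities and taking brackets proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pt2}]
Treat $M_j$ and $iuN_j$ as independent variables of degrees $2j$ and $2j+1$. There is exactly one variable in each degree $m\geq2$. With $\deg z=-2$ and $\deg\Lambda=1$, the operator $L$ has degree one. So $\Tr L^m$ is a homogeneous polynomial of degree $m$ over $\bZ[q^{\pm1}]$. We compute its linear term.

Put $V=-z^{-1}\Lambda^{-1}$, so that $V\Lambda=q\Lambda V$. To first order in the variables,
$$
L=\Lambda+V+\sum_j(q^j-1)\,iuN_jz^j+\sum_jq^{-j}(q^j-1)^2M_jz^jV .
$$
The trace is cyclic, as one checks on the monomials $z^a\Lambda^b$. By the $q$-binomial theorem, the coefficient of $M_j$ in $\Tr L^{2j}$ and the coefficient of $iuN_j$ in $\Tr L^{2j+1}$ are, up to a sign and a power of $q$,
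$$
2j\,(q^j-1)^2\binom{2j-1}{j}_q\qquad\text{and}\qquad(2j+1)(q^j-1)\binom{2j}{j}_q .
$$
These polynomials vanish only at roots of unity. The other terms of $\Tr L^m$ involve variables of lower degree. So the equations $\Tr L^m=m!\,u^2T_{m-2}$ can be solved successively, with coefficients of the stated form, and the $T_k$ are free generators.

Finally, suppose that a polynomial in the symbols has zero bracket for all $X,A,\Gamma$. Write it as $f(T_0,T_1,\dots)$. Theorem \ref{pt1} and \eqref{character} give $\chi(f(\sfp_0,\sfp_1,\dots))=0$. Lemma \ref{faithful} remains valid after extending scalars to $\bC((u))$, with the same proof, so $f=0$. This proves uniqueness.
\end{proof}

\begin{remark}
Let $X=(\bP^1)^3$, $A=(1,1,0)$ and $s=4\sin^2(u/2)$. The curves counted by $M_1^2$ and $M_2$ are pairs of disjoint rational curves with normal bundle $\cO(-1)^{\oplus2}$. This gives $\la M_1^2\ra_A=2/s^2$ and $\la M_2\ra_A=1/s^2$. The formula for $T_2$ yields
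$$
\la\tau_2[pt]\ra^X_A=\frac{2+\cos u}{3u^2}=\frac1{u^2}-\frac16+\cdots .
$$
The first two coefficients agree with the values $\la\tau_2[pt]\ra_0=1$ and $-\la\lambda_1\tau_2[pt]\ra_1=-1/6$ on $\bP^1\times\bP^1$ in class $(1,1)$.
\end{remark}

\begin{remark}
Theorem \ref{tau} also applies to exceptional descendants. For $n=3$, the formulae of \cite{DZ} give $\nabla\Omega_{0,0;0,1}=v\,\Lambda\nabla^{-1}\phi+(\Lambda+1)\nabla^{-1}v-2v$. On the $x$-axis, Lemma \ref{divisor} gives $\partial_{0,1}\log\cZ=(Z_{1,\tau_1E}-xN_1)ze^x+O(z^2)$. Comparing coefficients of $z$, we obtain
$$
\la\tau_1E\cdot p^*\Gamma\ra^{\tilde X}_{p^!A-e}=\Big(\frac{3u}2\cot\frac u2-2\Big)\la\tau_0(-E^2)\cdot p^*\Gamma\ra^{\tilde X}_{p^!A-e}.
$$
Theorem 1.3 of the arXiv version of \cite{HHKQ} has the factor $3-2\sin u/u$ instead, which differs from genus one on. On $\tilde\bP^3$ the genus one topological recursion relation gives $\la\tau_1E,[\ell]\ra_{1,\ell-e}=-\frac1{24}\la c_2,[\ell]\ra_{0,\ell-e}=-\frac14$, in agreement with the displayed formula.
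\end{remark}

\section{Generalized BPS numbers}

Let $n=3$, and let $\beta\neq0$ be a class with $c=\int_\beta c_1(X)$. If $c>0$ and $\alpha_1,\dots,\alpha_c\in H^4(X,\bZ)$, Pandharipande's generalized BPS numbers \cite{P} are defined by
\begin{equation}\label{Fano}
\sum_gu^{2g-2}\la\alpha_1,\dots,\alpha_c\ra^X_{g,\beta}=u^{-c}\sum_gn_{g,\beta}(\alpha_1,\dots,\alpha_c)\Big(2\sin\frac u2\Big)^{2g-2+c}.
\end{equation}
For the classes with $c=0$ they are defined by the Gopakumar-Vafa formula
\begin{equation}\label{CY}
\sum_{\beta,g}u^{2g-2}\la\ \ra^X_{g,\beta}\,y^\beta=\sum_{\beta,g}n_{g,\beta}\sum_{d\geq1}\frac1d\Big(2\sin\frac{du}2\Big)^{2g-2}y^{d\beta}.
\end{equation}
These numbers are integers, by Zinger \cite{Z} for $c>0$ and by Ionel-Parker \cite{IP} for $c=0$. For fixed $\beta$ they vanish in large genus, by Doan-Walpuski \cite{DW} and Doan-Ionel-Walpuski \cite{DIW} respectively.

\begin{proof}[Proof of Proposition \ref{BPS}]
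Let $\mathcal A$ be the ring of rational functions of $q$ with the two stated properties. We first treat $r=0$. Constant components with insertions in $H^4$ contribute zero. So the disconnected invariant is a finite sum of products of series \eqref{Fano} and one coefficient of the exponential of \eqref{CY}. After multiplication by $(iu)^cq^{c/2}$, the series \eqref{Fano} becomes
$$
\sum_gn_{g,\beta}(\alpha_1,\dots,\alpha_c)\,(-q)^{1-g}(q-1)^{2g-2+c}\in\mathcal A .
$$
For $c=0$, expand $\sum_gn_{g,\beta}(2-q-q^{-1})^{g-1}=\sum_ja_{j,\beta}q^j$ in $\bZ((q))$. The exponential of \eqref{CY} is $\prod_{\beta,j}(1-q^jy^\beta)^{-a_{j,\beta}}$, so its coefficients have integral expansions. By \eqref{CY} they are rational with the allowed poles. This proves the case $r=0$ for every six-manifold.

In general, Theorem \ref{pt1} replaces $\prod_j(k_j+2)!\,\tau_{k_j}[pt]$ by $u^{-2r}\prod_j\Tr L^{k_j+2}$. The product of traces is a polynomial over $\bZ[q^{\pm1}]$ in the $M_j$ and $iuN_j$, homogeneous of degree $2r+\sum k_j$. Consider a monomial with $s$ factors $iuN_j$. It gives $(iu)^s$ times a primary invariant of a blow-up, with insertions in integral $H^4$, in a class of Chern number
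$$
c'=c-2r-\sum k_j+s,\qquad c'\equiv c\pmod 2 .
$$
Here $c=\int_Ac_1(X)$. After multiplication by $(iu)^{c-\sum k_j}q^{c/2}u^{-2r}$, this invariant has the prefactor $\pm(iu)^{c'}q^{c'/2}$ times an element of $\bZ[q^{\pm1}]$. The case $r=0$, applied to the blow-up, shows that the product lies in $\mathcal A$.
\end{proof}

\end{document}
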